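# The limit of the random axial assignment problem in dimension at least 40

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2004, Martin, Mézard and Rivoire predicted the limiting optimal cost and the free energy of the random axial $d$-dimensional assignment problem. We prove these predictions for every $d\ge 40$. In particular, the optimal cost is $(c_d+o(1))n^{2-d}$, where $c_d$ is determined by a distributional equation and satisfies $c_d=e^{d-2}+\frac14+O(de^{-d})$. Previously the cost was known only up to a constant factor.

## 1. Introduction

Give the cells of $[n]^d$ independent $\mathrm{Exp}(1)$ weights. An *axial assignment* is a set of $n$ cells, one in each axis-parallel hyperplane. It is a $d$-tuple of permutations up to simultaneous relabelling. It is also a perfect matching of the complete $d$-partite $d$-uniform hypergraph with parts $V_1,\dots,V_d$ of size $n$. Let the *cost* $w(M)$ be $n^{d-1}$ times the total weight of $M$, and put
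$$C_n=\min_M w(M)/n .$$

### Previous results

For $d=2$, Aldous [1] proved the Mézard–Parisi prediction $C_n\to\pi^2/6$. For positive temperature when $d=2$, see Talagrand [14] and Shkrob [13].

For $d\ge3$, Martin, Mézard and Rivoire [10, 11] gave the first-moment lower bound $e^{d-2}$. Using the non-rigorous cavity method, they predicted that the system freezes when its replica-symmetric entropy vanishes, and that this determines $\lim C_n$. Frieze and Sorkin [5] deduced $C_n=O(\log n)$ from the theorem of Johansson, Kahn and Vu [6]. Frankston, Kahn, Narayanan and Park [4] removed the logarithm. The best bounds were therefore
$$e^{d-2}-o(1)\le \mathbb E C_n\le K_0e^{d-1}$$
with a large absolute constant $K_0$. To my knowledge, even the existence of the limit was open for every $d\ge3$.

### The result

Let $(w_j)$ be a rate-one Poisson process on $(0,\infty)$. The cavity equation of [10, 11] is
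$$X\overset{\rm law}=\frac1Y,\qquad Y=\sum_j e^{-\beta w_j}Q_j,\tag{1}$$
where the $Q_j$ are independent products of $d-1$ independent copies of $X$. Call $X\ge0$ *regular* if $0<\mathbb EX<\infty$ and $\mathbb EX^2\le(1+1/d)(\mathbb EX)^2$. The energy and entropy of a solution are
$$c(\beta)=\mathbb E\Big[Y^{-1}\sum_jw_je^{-\beta w_j}Q_j\Big],\qquad s(\beta)=d\,\mathbb E\log Y-(d-2)\beta c(\beta).$$

**Theorem 1.** *Let $d\ge40$ and $\beta_0=2d^{-5}$. For $0<\beta\le\beta_0$, equation (1) has a unique regular solution in law. The function $s$ has a unique zero $\beta_d$ in this interval. Put $c_d=c(\beta_d)$. As $n\to\infty$:*

*(a) $C_n\to c_d$ in $L^1$. Moreover $c_d=e^{d-2}+\frac14+O(de^{-d})$.*

*(b) For $0<\beta<\beta_d$, the number of assignments of cost at most $c(\beta)n$ is $e^{n(s(\beta)+o(1))}$ with high probability (whp).*

*(c) For every $\beta>0$, in probability,*
$$\frac1n\log\sum_Me^{-\beta w(M)}\longrightarrow\begin{cases}s(\beta)-\beta c(\beta),&\beta\le\beta_d,\\-\beta c_d,&\beta\ge\beta_d.\end{cases}$$

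Part (c) is the frozen free energy conjectured in [10, (7)]. The cases $3\le d\le39$ remain open.

### Method

One step resembles the second-moment argument of Alon, Defant and Kravitz [2] for rainbow stackings, since sharpened in [9]. They sort pairs of permutation tuples by the fixed points of the relative permutations, and use convexity to show that only the extreme overlaps matter. Section 3 does the same for assignments.

Here that cannot finish the proof, because the first-moment bound is not sharp. We use it instead to show that two random cheap matchings have small overlap whenever the entropy is positive. Section 4 proves that small overlap forces equation (1). It uses exchangeable limits of Gibbs measures, as in Panchenko [12]. Section 5 integrates the resulting differential equation for the entropy. Section 6 passes from almost perfect to perfect matchings.

### Conventions and tools

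We put on each cell a Poisson process of *edges*, whose costs have rate $n^{1-d}$ on $(0,\infty)$. The cheapest edges reproduce the original model, so $C_n$ is unchanged. For fixed $c$, whp no cell has two edges of cost at most $cn$, so the counts in (b) are also unchanged.

The costs at a vertex form a rate-one Poisson process. Keeping each edge independently with probability $q$ gives a copy of the model with costs divided by $q$. On $r$ prescribed cells, with repetition allowed, the expected number of choices of distinct edges with total cost at most $xn$ is
$$n^{(1-d)r}(xn)^r/r!.\tag{2}$$

Let $N_n(c,\rho)$ count the matchings with at least $(1-\rho)n$ edges and cost at most $cn$. By (2),
$$\mathbb EN_n(c+\rho,\rho)\le e^{n(S_0(c)+o_\rho(1))},\qquad S_0(c):=\log c-(d-2).\tag{3}$$
Here $o_\rho(1)$ tends to zero when $n\to\infty$ and then $\rho\to0$.

We use the Mecke formula [8, Chapter 4], the Aldous–Hoover theorem [7, Chapter 7], and the following result.

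**Spread theorem** ([4, Theorem 1.7] and the remark after it). *Let $\mathbf M$ be a random set of at most $\ell$ cells, with rational probabilities, such that $\mathbb P(F\subseteq\mathbf M)\le\kappa^{-|F|}$ for all $F$. For independent $\mathrm{Exp}(1)$ weights, with probability tending to one as $\ell\to\infty$, some set in the support of $\mathbf M$ has weight at most $K_0\ell/\kappa$. In particular, $C_n=O_d(1)$ whp.*

Throughout, $d\ge40$, $\delta=d^{-9}$, $\theta=1/\beta$, $u=e^{-\beta w}$ and $u_j=e^{-\beta w_j}$. The points $u_j$ have intensity $\theta\,du/u$ on $(0,1)$.

## 2. The cavity equation

Attach i.i.d. marks $z_j$ to the points $w_j$. An *admissible sum* with parameters $(a,\beta,\Pi)$ is
$$T=1-a+\sum_jg(w_j,z_j),\qquad g(w,z)=a\beta e^{-\beta w}\Pi(z),$$
where $0\le a\le1$, $0<\beta\le\beta_0$, $\Pi\ge0$, $\mathbb E\Pi=1$ and $\mathbb E\Pi^2\le3$. Thus $\mathbb ET=1$ and $\operatorname{Var}T=\int g^2\le3\beta/2$, where $\int$ is taken against the intensity measure. Put
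$$\xi(T)=\frac{T^{-1}}{\mathbb ET^{-1}},\qquad V=\sum_j\beta w_jg(w_j,z_j),\qquad \mathcal E(T)=\mathbb E[V/T].$$

**Lemma 2.** *Admissible sums on the same marked process satisfy the following.*

*(a) $1\le\mathbb ET^{-q}\le1+64\beta$ for $q=1,\dots,6$.*

*(b) If $W$ is a product of four reciprocals of admissible sums, then $\mathbb E[W(T-T')^2]\le2\int(g-g')^2$.*

*(c) Let $\Delta=\|\Pi-\Pi'\|_2+|a-a'|+|\log(\beta/\beta')|$. Then $\|1/T-1/T'\|_2$ and $\|\xi(T)-\xi(T')\|_2$ are at most $\Delta/d^2$, and*
$$|\mathcal E(T)-\mathcal E(T')|\le2|a-a'|+\Delta/d^2.$$

*Proof.* (a) We have $\int_0^1(1-e^{-ux})\,du/u\ge\log(1+x)$. The function $x\mapsto x^{-1}\log(1+tx)$ is convex and decreasing. Jensen's inequality under the size-biased law of $\Pi$ therefore gives $\mathbb E\log(1+t\Pi)\ge\frac13\log(1+3t)$. Hence
$$\mathbb Ee^{-tT}\le e^{-t(1-a)}(1+3a\beta t)^{-1/(3\beta)}\le(1+3\beta t)^{-1/(3\beta)}.$$
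Integration against $t^{q-1}/(q-1)!$ gives $\mathbb ET^{-q}\le\prod_{l\le q}(1-3l\beta)^{-1}\le1+64\beta$. The lower bound is Jensen's inequality.

(b) With $f=g-g'$, the difference $T-T'$ is the compensated Poisson sum of $f$. Let superscripts denote added points. The Mecke formula gives
$$\mathbb E[W(T-T')^2]=\int f(x)^2\,\mathbb EW^{x}+\iint f(x)f(y)\,\mathbb E[W^{x,y}-W^x-W^y+W].$$
By (a), $\mathbb EW^x\le\mathbb EW\le1.01$. Let $G$ be the sum of the four jump functions in $W$. Differentiating twice and using (a) bounds the expected second difference by $2.02\,G(x)G(y)$. The double integral is thus at most $2.02\int f^2\int G^2$, and $\int G^2\le24\beta_0$.

(c) Put $\kappa=\sqrt{3\beta_0/2}$, so that $3\kappa\le d^{-2}$. Change one parameter at a time, differentiating in $\log\beta$ for the last. Direct integration shows that both $g$ and $\beta wg$ change by at most $\kappa\Delta$ in $L^2$. Hence
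$$\|1/T-1/T'\|_2\le\sqrt2\kappa\Delta,\qquad\|V-V'\|_2\le|a-a'|+\kappa\Delta,$$
the first by (b). The claims follow from $\|V\|_2,\|1/T\|_2\le1.01$ and $\mathbb ET^{-1}\ge1$. ∎

### Existence and stability

A product $\Pi$ of $d-1$ independent regular variables of mean one has $\mathbb E\Pi^2\le3$. For two such products, coupled factor by factor,
$$\|\Pi-\Pi'\|_2\le2d\max_l\|\xi_l-\xi_l'\|_2.\tag{4}$$
Consider the map $\xi\mapsto\xi(T)$, where $T$ has parameters $(1,\beta,\Pi)$ and the factors of $\Pi$ are copies of $\xi$. By Lemma 2, it preserves the regular laws of mean one and contracts the Wasserstein distance $W_2$ by a factor $2/d$. These laws form a complete metric space, so there is a unique fixed point $\xi_\beta$.

Equation (1) determines the scale. Its unique regular solution is
$$X_\beta=(\beta\,\mathbb ET^{-1})^{1/d}\xi_\beta,$$
and at the fixed point $\mathcal E(T)=\beta c(\beta)$.

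More generally, let $\xi_1,\dots,\xi_d$ be independent and regular with mean one. Suppose each $\xi_i$ has the law of $\xi(T_i)$, where $T_i$ has parameters $(a,\beta',\prod_{l\ne i}\xi_l)$. Put $L=1-a+|\log(\beta'/\beta)|$ and $r=\max_iW_2(\xi_i,\xi_\beta)$. Then $r\le(2dr+L)/d^2$. So $T_i$ can be coupled to the fixed point with $\Delta\le2L$, and
$$|\mathcal E(T_i)-\beta c(\beta)|\le2(1-a)+2L/d^2.\tag{5}$$

**Lemma 3.** *The function $c(\beta)$ is continuous and strictly decreasing, and $\beta c(\beta)\ge1$. Let $\beta(c)$ be its inverse and put $S(c)=s(\beta(c))$. Then*
$$S'(c)=\beta(c),\qquad0\le S_0(c)-S(c)\le1/c,\qquad S(c)=S_0(c-\tfrac14)+O(d/c^2).$$

*Proof.* Let $P$ be a product of $d$ independent copies of $X_\beta$. It has the law of $\beta\Pi/T$ with $\Pi$ and $T$ independent. By Lemma 2(a), $\beta^q\le\mathbb EP^q\le\beta^q(1+65d\beta)$ for $q=2,3$. The Mecke formula gives
$$1=\int_0^\infty\mathbb E\frac{uP}{1+uP}\,dw,\qquad c(\beta)=\int_0^\infty w\,\mathbb E\frac{uP}{1+uP}\,dw.\tag{6}$$
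Subtract the first identity from $\beta$ times the second, and use $0\le\frac x{1+x}-x+x^2\le x^3$. The linear term vanishes, and we get
$$|\beta c(\beta)-1-\theta\,\mathbb EP^2/4|\le\theta\,\mathbb EP^3/2.$$
Hence
$$|c(\beta)-1/\beta-1/4|\le17d\beta<1/100.\tag{7}$$
By (5), $\beta c(\beta)$ is $2d^{-2}$-Lipschitz in $\log\beta$. The first assertions follow.

For any regular $X$, define $Y$ as in (1), and put
$$\Phi(\beta,X)=d\,\mathbb E\log Y-(d-1)\int_0^\infty\mathbb E\log(1+uX_1\cdots X_d)\,dw.$$
Integration by parts and (6) give $\phi(\beta):=\Phi(\beta,X_\beta)=s(\beta)-\beta c(\beta)$. We claim that $\phi'=-c$.

As $\beta'\to\beta$, couple the solutions so that $D=X_{\beta'}-X_\beta$ has $\|D\|_2=O(|\beta'-\beta|)$. Interpolate linearly in both arguments of $\Phi$. The interpolants are regular, so Lemma 2(a) justifies differentiation. By the Mecke formula, the derivative in the direction $D$ is
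$$d(d-1)\int_0^\infty\mathbb E\big[uD_1X_2\cdots X_{d-1}\big(\psi(1/Y)-\psi(X_d)\big)\big]\,dw,$$
where $\psi(t)=t/(1+uX_1\cdots X_{d-1}t)$, and $Y$ and $X_d$ are independent of the other variables. The function $\psi$ is 1-Lipschitz, and $W_1(1/Y,X)\to0$ uniformly along the interpolation by Lemma 2(c). So this derivative is $o(|\beta'-\beta|)$. By (6), $\partial_\beta\Phi$ tends to $-dc(\beta)+(d-1)c(\beta)$. This proves the claim.

It follows that $S(c)=\min_\beta(\phi(\beta)+\beta c)$ and $S'(c)=\beta(c)$. At the fixed point,
$$d\,\mathbb E\log Y=\log\theta+(d-1)\log\mathbb ET^{-1}+d\,\mathbb E\log T=\log\theta+O(d\beta).$$
Thus $S_0(c)-S(c)\to0$ as $c\to\infty$, and
$$S_0(c)-S(c)=\int_c^\infty(\beta(x)-1/x)\,dx.$$
By (7), $0\le\beta(x)-1/x\le x^{-2}$ and $\beta(x)=(x-\frac14)^{-1}+O(d/x^3)$. Integration finishes the proof. ∎

Since $S(c(\beta_0))\le S_0(d^5)<0$, the increasing function $S$ has a unique zero $c_d$. Lemma 3 gives $c_d\ge e^{d-2}$ and the expansion in Theorem 1(a).

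## 3. The second moment

For $K\ge1$, put $U(y)=y/K+K\max(y,0)^2/2$. For $c,h>0$, sum over all matchings, perfect or not:
$$Z(c,h)=\sum_M\exp\big\{-nU(w(M)/n-c)-h(n-|M|)\big\}.$$
Let $\langle\cdot\rangle$ denote averaging over independent samples from the corresponding Gibbs measure, and put $\Lambda=e^h$. We record four facts.

**(F1)** Every summand is at most $e^{nc/K}$. A perfect matching of cost at most $cn$ contributes at least $1$.

**(F2)** Adding an edge of cost $w$ multiplies a summand by at most $\Lambda e^{-w/K}$. In particular, this bounds the Gibbs probability of that edge, so $\mathbb E\langle(w(M)/n)^2\rangle$ is bounded in $n$.

**(F3)** $\operatorname{Var}\log Z=O(n)$. Indeed, deleting the edges at one vertex of $V_1$ changes $\log Z$ by at most $\log(1+\Lambda\sum_je^{-w_j/K})$, and the Efron–Stein inequality applies.

**(F4)** Call $M$ *good* if it is counted by $N_n(c+\rho,\rho)$. Given $\rho$ and $c_2$, if $K,h$ are large and $c\le c_2$, then whp the other matchings contribute at most $e^{-n}$ to $Z$. Indeed, each contributes at most $e^{-3n}e^{-w(M)}$, and $\mathbb E\sum_Me^{-w(M)}\le2^n$.

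**Lemma 4.** *Fix $c_d<c_1<c_2$ and $0<\eta\le\min(S(c_1)/8,\delta/100)$. The following holds for all sufficiently large $K,h$ and all $c\in[c_1,c_2]$. If, along a subsequence, $n^{-1}\log Z$ converges in probability to a constant that is at least $S(c)-3\eta$, then along that subsequence*
$$\mathbb E\big\langle\mathbf 1\{|M\cap M'|>\delta n\}\big\rangle\to0.\tag{8}$$

*Proof.* We choose $\rho$ small below, and then $K,h$ large. By (F4), only good matchings matter. By (F1), whp every matching has Gibbs probability at most $e^{-n(S(c)-4\eta)}$. Write $S_0=S_0(c)\ge0$. For $d\ge40$ we have $S_0-S(c)\le e^{2-d}\le\delta/100$. So whp every pair has probability at most
$$e^{-n(2S_0-\delta/10)}.\tag{9}$$

To count pairs of perfect matchings sharing $tn$ edges, choose the first matching, the shared edges, and the rest of the second. The cells can be chosen in at most $n!^{d-1}\binom n{tn}((1-t)n)!^{d-1}$ ways. Apply (2) to the union, which has $(2-t)n$ edges and cost at most $2cn$. The expected number of pairs has exponential rate at most
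$$(2-t)S_0-t\log t+(d-2)(1-t)\log(1-t)+(2-t)\log\frac2{2-t}.$$
This is at most $2S_0+t(\chi(t)-S_0)$, where
$$\chi(t)=\log(1/t)+1-(d-2)(1-t).$$
By Stirling's formula, allowing good matchings in place of perfect ones adds $o_\rho(1)$ to this bound, uniformly in $t$ and $c$.

The function $\chi$ is convex. For $d\ge40$ it is at most $-1$ at both $t=\delta$ and $t=0.9$. So for $t\in[\delta,0.9]$ the rate is at most $2S_0-\delta+o_\rho(1)$. By (9) and Markov's inequality, these overlaps have negligible probability. If $S_0\ge2$, the same holds for $t\ge0.9$, since there $\chi(t)\le1.11$.

It remains to treat $S_0\le2$ and $v:=1-t\le0.1$. Fix a small $v_1>0$.

Suppose first that $v\le v_1$. Given $M$, the matching $M'$ is determined by a subset of $M$ and a matching of cost at most $2c_2n$, each with at most $v_1n$ edges. By (2), the expected number of such small matchings is at most $\sum_{r\le v_1n}\binom nr^d(2c_2n)^r/r!$. If $v_1$ is small enough, whp every $M$ therefore has at most $e^{nS(c_1)/4}$ such partners. Their total probability is at most $e^{-nS(c_1)/4}$.

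Now suppose that $v_1\le v\le0.1$. Both $M\setminus M'$ and $M'\setminus M$ lie in the set left uncovered by $M\cap M'$. This set has $vn$ vertices in each part, and each of the two matchings misses at most $\rho n$ of them. Let $H$ be the binary entropy function. By (2), the expected number of such pairs of differences has rate at most
$$dH(v)+2(d-1)v(\log v-1)+2v\log(ec/v)+o_\rho(1).$$
Since $H(v)\le v(1-\log v)$, this is at most
$$v\big[(d-4)\log v+d+2S_0\big]+o_\rho(1)\le-v_1+o_\rho(1).$$
For small $\rho$, whp no such pair exists. ∎

## 4. Small overlap forces the cavity equation

**Proposition 5.** *Fix $K,c,h$. Suppose that along a subsequence (8) holds and, in probability under $\mathbb E\langle\cdot\rangle$,*
$$U'(w(M)/n-c)\to\beta,\qquad1-|M|/n\to\varepsilon\le1/3\tag{10}$$
*for constants $\beta,\varepsilon$. Then $\beta\le\beta_0$, and every limit point $\bar c$ of $\mathbb E\langle w(M)\rangle/n$ satisfies $|\bar c-c(\beta)|\le5\varepsilon c(\beta)$.*

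Note that $\beta\ge1/K$. We pass to further subsequences so that the mean cost and all the arrays below converge.

### The limiting structure

Label the vertices by $[d]\times[n]$. Let $\sigma_v^\ell$ indicate that $v$ is uncovered in the $\ell$th Gibbs sample. The limit in law of $(\sigma_v^\ell)$ is the *full array*. Its law is invariant under permutations of the samples, and of the vertices within each part.

Fix $i\in[d]$ and put $v_0=(i,1)$. Let $\langle\cdot\rangle_0$ be the Gibbs measure conditioned on $v_0$ being uncovered. By (F2), this event has Gibbs probability at least $(1+\Lambda\sum_je^{-w_j/K})^{-1}$, a positive variable whose law does not depend on $n$. So $\varepsilon>0$, and (10) also holds for $\langle\cdot\rangle_0$.

A *state* is a tuple $\alpha=(\alpha_1,\dots,\alpha_d)$ of measurable functions $[0,1]\to[0,1]$, modulo null sets. States form a separable space under the $L^1$ distance, and we fix jointly measurable representatives.

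By the Aldous–Hoover theorem, the limiting array for $\langle\cdot\rangle_0$ has the following form. There are a random probability measure $\mu$ on states, independent samples $\alpha^\ell$ from $\mu$, and independent uniform labels $z_v$. Given these, the entries are independent Bernoulli variables, with mean $\alpha_l^\ell(z_v)$ when $v$ is in part $l$. (To apply the theorem, interleave the parts at random and record the part in each entry.) By (10), $\int\alpha_l=\varepsilon$ almost surely for every $l$.

Take an independent Poisson process $(w_j)$ with independent uniform marks $(z_{j,l})_{l\ne i}$. Write $\mathbf E$ for expectation over this process alone. Put
$$A_j^\alpha=\Lambda\prod_{l\ne i}\alpha_l(z_{j,l}),\qquad x_j^\alpha=u_jA_j^\alpha,\qquad Y^\alpha=1+\sum_jx_j^\alpha,$$
$$B_j=\int A_j^\alpha\,\mu(d\alpha),\qquad\bar Y=1+\sum_ju_jB_j.$$

The full array has the same description as above, with two changes:

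- States are drawn from $Y^\alpha\mu(d\alpha)/\bar Y$.
- In state $\alpha$, independently of the other entries, $v_0$ is uncovered with probability $1/Y^\alpha$ and uses edge $j$ with probability $x_j^\alpha/Y^\alpha$.

To see this, write each matching as one avoiding $v_0$, plus at most one edge at $v_0$. The edges at $v_0$ are independent of $\langle\cdot\rangle_0$, and their other endpoints are uniform. By (10), adding edge $j$, when possible, multiplies the weight by $\Lambda u_j+o(1)$. By (F2), edges of cost above a large constant contribute arbitrarily little. The remaining edges whp have distinct other endpoints outside any fixed finite set. Up to these errors, each finite-dimensional Gibbs probability is a bounded continuous function of a finite-dimensional marginal of $\langle\cdot\rangle_0$. These random marginals converge in law, because their moments are probabilities for the array. This proves the description. With the tail bound in (F2), it also gives
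$$\bar c=\mathbb E\,\mathbf E\Big[\bar Y^{-1}\sum_jw_ju_jB_j\Big].\tag{11}$$

### Two identities

For states $\alpha,\alpha'$, let $P_l$ be the law of $(\alpha_l(z),\alpha_l'(z))$ for uniform $z$. Put $\mathcal P=(P_1,\dots,P_d)$. For the first two samples, $\mathcal P$ can be read off the full array in a way that does not depend on $i$, as follows.

The array determines the random measure from which its rows are sampled independently. Under that measure, let $X_v^\ell$ be the conditional probability of $\sigma_v=1$ given all other coordinates, evaluated at row $\ell$. Given the labels, those coordinates determine the state, by the law of large numbers. Hence $X_v^\ell=\alpha_l^\ell(z_v)$ for $v\ne v_0$ in part $l$, and $X_{v_0}^\ell=1/Y^{\alpha^\ell}$. Thus $P_l$ is the empirical law of $(X_v^1,X_v^2)$ over part $l$. The same procedure recovers $\mathcal P$ after column $v_0$ is deleted.

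By exchangeability, given $\mathcal P$, the pair $(X_{v_0}^1,X_{v_0}^2)$ has law $P_i$.

Given $\mathcal P$, the first two samples use the same edge at $v_0$ with probability at most $\delta$. Indeed, at finite $n$, multiply the indicator of this event by a nonnegative function of finitely many entries outside column $v_0$. By symmetry we may average the choice of $v_0$ over all but finitely many vertices of $V_i$. Now apply (8) and pass to the limit.

From now on, let $\alpha,\alpha'$ be independent samples from $\mu$. Write $Y,Y',x_j,x_j'$ for the corresponding quantities. For bounded measurable $F=F(\mathcal P)\ge0$, put
$$[G]_F=\mathbb E\big[F\,\mathbf E(G/\bar Y^2)\big].$$
We have shown that, for bounded measurable $f$,
$$\big[YY'f(1/Y,1/Y')\big]_F=\big[YY'P_i(f)\big]_F,\tag{12}$$
$$\Big[\sum_jx_jx_j'\Big]_F\le\delta\,[YY']_F.\tag{13}$$
In particular, $[Y]_F=[Y']_F=\varepsilon[YY']_F$.

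The factor $YY'/\bar Y^2$ is positive. So **any almost sure property of $\mathcal P$ proved for one choice of $i$ holds for every choice of $i$.**

### Step 1: a lower bound on the typical size of $Y$

Put $\tau=d^{-5}$ and $\zeta=d^{-7}$. Given $\alpha$, let $(A,B)$ be a fresh copy of $(A_j^\alpha,B_j)$. Define
$$\Gamma(t)=1+\theta\,\mathbf E\min(A,t).$$
Since $\Gamma(t)/t$ decreases strictly from $\infty$ to $0$, there is a unique $y=y(\alpha)$ with $\Gamma(\tau y)=y$. Also $\Gamma(t)\le y+t/\tau$ for all $t$. We claim that almost surely
$$\varepsilon y\ge1-4d^{-2}.\tag{14}$$

Call $j$ *small* if $x_j\le\zeta(Y-x_j)$. If $j$ is not small, then $Yx_j\le(1+1/\zeta)x_j^2$. Thus
$$Y^2\le Y+\sum_{j\text{ small}}Yx_j+(1+1/\zeta)\sum_jx_j^2.$$
Adding a point can only increase $\bar Y$. The Mecke formula therefore gives
$$\mathbf E\sum_{j\text{ small}}\frac{Yx_j}{\bar Y^2}\le\theta\,\mathbf E\int_0^1\frac{(Y+uA)A}{\bar Y^2}\mathbf 1\{uA\le\zeta Y\}\,du\le(1+\zeta)\,\mathbf E\frac{Y(\Gamma(\zeta Y)-1)}{\bar Y^2}.$$
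Combine these bounds, divide by $1+\zeta$, and use $\Gamma(\zeta Y)\le y+d^{-2}Y$. This gives
$$(1-2d^{-2})\,\mathbf E\frac{Y^2}{\bar Y^2}\le y\,\mathbf E\frac Y{\bar Y^2}+\frac1\zeta\,\mathbf E\frac{\sum_jx_j^2}{\bar Y^2}.\tag{15}$$

Suppose (14) fails with positive probability. Let $F$ indicate that it fails for $\alpha$ and that $\|\alpha-\alpha'\|_1<\gamma$. By separability, $\mathbb EF>0$ for every $\gamma>0$. Put $m=[YY']_F$, so that $m\ge(1+\theta\Lambda)^{-2}\,\mathbb EF>0$.

Integrate (15) against $F$. Replacing $Y^2$ by $YY'$ and $x_j^2$ by $x_jx_j'$ causes an error $O(\gamma)m$, with a constant depending only on $d,\theta,\Lambda$. By (12) and (13),
$$(1-2d^{-2})m\le(1-4d^{-2})m+d^{-2}m+O(\gamma)m.$$
This is false for small $\gamma$, which proves (14).

In particular $y\ge2$. Since $y\le1+\theta\tau y$, we get $\beta\le2\tau=\beta_0$.

### Step 2: every state is regular

Put $k=d^2$ and $\Psi(Y,\bar Y)=Y^{-k}\bar Y^{-1}$. Apply the Mecke formula to $\sum_ju_j(A_j^\alpha\partial_1+B_j\partial_2)\Psi$ and integrate in $u$. This gives the exact identity
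$$\mathbf E\big[\Psi\cdot(k+1-k/Y-1/\bar Y)\big]=\theta\,\mathbf E\big[\Psi(Y,\bar Y)-\Psi(Y+A,\bar Y+B)\big].$$
Since $B\ge0$, it follows that
$$\mathbf E[\Psi J(Y)]\le(k+1)\,\mathbf E\Psi,\qquad J(t):=\frac kt+\theta\,\mathbf E\big[1-(1+A/t)^{-k}\big].$$

The function $J$ is decreasing. Put $t_0=y/(1+3/k)$. Replace $A$ by $\min(A,\tau y)$, and use $1-(1+x)^{-k}\ge kx(1-(k+1)x/2)$. The definition of $y$ then gives
$$J(t_0)\ge(k+3)(1-(k+1)\tau)\ge k+2.$$
So the event $Y\le t_0$ contributes at most a fraction $(k+1)/(k+2)$ of $\mathbf E\Psi$. Hence, using (14),
$$\mathbf E\Psi\le(k+2)t_0^{-k}\,\mathbf E\bar Y^{-1}\le R\,\mathbf E\bar Y^{-1},\qquad R:=(k+2)e^3\Big(\frac\varepsilon{1-4d^{-2}}\Big)^k.$$

Let $F$ depend only on the first marginals of $\mathcal P$. Averaging $Y'$ over $\alpha'$ gives $\bar Y$. So (12), with $f(t,t')=t^{k+1}$, yields
$$\Big[YY'\int\alpha_i^{k+1}\Big]_F=[Y^{-k}Y']_F\le R\,[Y']_F=R\varepsilon\,[YY']_F.$$
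As $F$ is arbitrary, $\int\alpha_i^{k+1}\le R\varepsilon$ almost surely. Jensen's inequality for the density $\alpha_i/\varepsilon$ gives
$$\varepsilon^{-2}\int\alpha_i^2\le\frac{((k+2)e^3)^{1/k}}{1-4d^{-2}}\le1+\frac1d.$$
Since $i$ was arbitrary, all the mean-one variables $\xi_l=\alpha_l/\varepsilon$ are regular.

### Step 3: there is only one state

Put $y_0=\mathbf EY=1+\theta\Lambda\varepsilon^{d-1}$ and $a=1-1/y_0$. Since $y_0\ge y$, we have $\varepsilon y_0\ge1/2$ and $1-a\le2\varepsilon$. By Step 2,
$$T=Y/y_0,\qquad T'=Y'/y_0,\qquad\bar T=\bar Y/y_0$$
are admissible sums with the same $a$ and $\beta$. For $\bar T$ this uses Jensen's inequality.

Let $D_l=\|\xi_l-\xi_l'\|_2^2$ and $D=\max_lD_l$. Take $f(t,t')=(t-t')^2/\varepsilon^2$. Lemma 2(b) and (4) give
$$\mathbf E\Big[\frac{YY'}{\bar Y^2}f\Big(\frac1Y,\frac1{Y'}\Big)\Big]=\frac1{(\varepsilon y_0)^2}\,\mathbf E\frac{(T-T')^2}{TT'\bar T^2}\le16\beta d^2D\le\frac D4.$$
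By Chebyshev's inequality, $T,T',\bar T$ all lie in $[0.9,1.1]$ with probability at least $0.9$. So $\mathbf E[YY'/\bar Y^2]\ge1/2$.

Apply (12) with $F=\mathbf 1\{D_i=D\}$. It gives $\frac12\mathbb E[FD]\le\frac14\mathbb E[FD]$, so $D=0$ almost surely on $\{D_i=D\}$. This holds for every $i$. Hence $\alpha=\alpha'$ almost surely, $\mu$ is a point mass, and $\bar Y=Y$.

The law of $Y$ is determined by $\mathcal P$. So (12) now says that, almost surely, $\alpha_i(z)$ has the law of $1/Y$. Equivalently, $\xi_i$ has the law of $\xi(T)$. This holds for every $i$, so (5) applies and gives
$$|\mathcal E(T)-\beta c(\beta)|\le5\varepsilon.$$
By (11), $\beta\bar c=\mathbb E\,\mathcal E(T)$. Since $\beta c(\beta)\ge1$, Proposition 5 follows. ∎

## 5. Counting almost perfect matchings

We first show that the first moment is nearly correct at very large cost.

**Lemma 6.** *For each $\eta>0$ and all sufficiently large $c$, whp $N_n(c,0)\ge e^{n(S_0(c)-\eta)}$.*

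*Proof.* Let $b$ be large and put $\gamma=b^{-1/d}$. In this proof, $o_b(1)$ tends to zero as $b\to\infty$. Process the vertices of $V_1$ in order until $\gamma n$ remain. At each vertex, choose an available edge with probability proportional to $e^{-w/b}$.

When $r$ vertices remain in each part, let $R_r$ be the normalizing sum and $W_r$ the chosen cost. The pairs $(R_r,W_r)$ are independent. Put $\theta_r=b(r/n)^{d-1}\ge b^{1/d}$. After rescaling costs, $R_r/\theta_r$ is an admissible sum $T$ with parameters $(1,1/\theta_r,1)$, and $\mathbb EW_r=b\,\mathcal E(T)$. Both $V$ and $1/T$ tend to $1$ in $L^2$ as $b\to\infty$. Hence, uniformly in $r$,
$$\mathbb E\log R_r=\log\theta_r+o_b(1),\qquad\mathbb EW_r=(1+o_b(1))b.$$

For fixed $b$ the variances are bounded. So whp the output has cost $(1+o_b(1))bn$, and its probability given the edges is
$$\prod_r\frac{e^{-W_r/b}}{R_r}=e^{-n(S_0(b)+o_b(1))}.$$
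The edges on the remaining vertices have not been examined. By the spread theorem, whp they complete the matching at cost $O_d(\gamma^{2-d})n=o_b(1)bn$.

Thus, whp over the edges, the procedure has probability at least $1/2$ of giving an output with all three properties. There are then at least $e^{n(S_0(b)-o_b(1))}$ such outputs, and their completions are distinct. Take $b=e^{-\eta/2}c$. ∎

**Proposition 7.** *For $c_1>c_d$ and $\eta,\rho>0$, whp*
$$N_n(c_1,0)\le e^{n(S(c_1)+3\eta)},\qquad N_n(c_1+\rho,\rho)\ge e^{n(S(c_1)-3\eta)}.$$

*Proof.* We may assume $\eta$ is as small as Lemma 4 requires. Choose $c_2>\max(c_1,2/\eta)$ to which Lemma 6 applies. Then decrease $\rho$ as needed, and take $K,h$ large. It suffices to find, within any subsequence, a further one along which the bounds hold whp.

For fixed $K$, the function $n^{-1}\log Z(c,h)+Kc^2/2$ is convex in $(c,h)$. Also
$$-h\le n^{-1}\,\mathbb E\log Z\le c/K+\log(1+K).$$
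By compactness and (F3), along a subsequence $n^{-1}\log Z(c,h)$ converges in probability to a deterministic locally Lipschitz function $p(c,h)$. Choose the large value $h$ so that $p$ is differentiable at $(c,h)$ for almost every $c$, and write $p(c)=p(c,h)$.

Lemmas 3 and 6, together with (3), (F1) and (F4), give
$$|p(c_2)-S(c_2)|\le\eta.\tag{16}$$

Let $c\in[c_1,c_2]$ be a point of differentiability with $p(c)\ge S(c)-3\eta$. For $t$ of either sign,
$$Z(c+t,h)/Z(c,h)\ge\big\langle\exp\{ntU'(w(M)/n-c)-nKt^2/2\}\big\rangle.$$
Likewise $Z(c,h+t)/Z(c,h)=\langle e^{-t(n-|M|)}\rangle$. Markov's inequality gives the two limits in (10), with $\beta=\partial_cp$ and $\varepsilon=-\partial_hp$. By (F4), $\varepsilon\le\rho$. Lemma 4 gives (8). So Proposition 5 applies, and $|\bar c-c(\beta)|\le5\rho\,c(\beta)$.

If $\beta=1/K$, then $\bar c\le c$ by the form of $U'$ and (F2). But $c(\beta)\ge K$, so this is impossible for large $K$. Hence $\beta>1/K$, and $\bar c=c+(\beta-1/K)/K$ is within $1/K$ of $c$. The function $\beta(\cdot)=S'$ is locally uniformly continuous. For small $\rho$ and large $K$ we therefore get
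$$|p'(c)-S'(c)|\le\frac\eta{c_2-c_1}.$$

This holds at almost every $c\in[c_1,c_2]$ where $p(c)\ge S(c)-3\eta$. Integrate downward from (16). As long as that condition holds, we have $|p-S|\le2\eta$, so by continuity it never fails. Thus $|p(c_1)-S(c_1)|\le2\eta$. Both claims now follow from (F1) and (F4). ∎

## 6. From almost perfect to perfect matchings

A fixed small set of uncovered vertices cannot be matched cheaply. We use the freedom to choose that set. Call a vertex set an *$m$-set* if it has $m$ vertices in each part.

**Lemma 8.** *Let $m=\Theta(n)$, and let $\mathcal F$ be a deterministic family of at least $\binom nm^de^{-o(n)}$ $m$-sets. Then whp some member of $\mathcal F$ has a perfect matching of cost at most $K_0(4e)^dm$.*

*Proof.* We pass to a spread link, as in [3]. Let $I$ be uniform in $\mathcal F$. Choose a maximal vertex set $J$ with $\mathbb P(J\subseteq I)\ge(2m/n)^{|J|}$. This probability is at most $e^{o(n)}(m/n)^{|J|}$, so $|J|=o(n)$. Condition on $J\subseteq I$. By maximality, every set $L$ disjoint from $J$ now satisfies
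$$\mathbb P(L\subseteq I)\le(2m/n)^{|L|}.$$

Take $m$ slots, each with room for one vertex from each part. Put the vertices of $J$ in distinct fixed slots. In each part, distribute the vertices of $I\setminus J$ uniformly among the free slots, of which there are at least $m/2$. The slots form a random set $\mathbf M$ of $m$ cells that covers $I$ exactly.

Let $F$ be a set of cells that can occur in $\mathbf M$. Suppose $f_0$ of them avoid $J$; each of the others meets $J$ once. The set $L$ of vertices of $F$ outside $J$ has size $(d-1)|F|+f_0$. There are at most $m^{f_0}$ choices of slots for the cells avoiding $J$. Using $N(N-1)\cdots(N-t+1)\ge(N/e)^t$, we get
$$\mathbb P(F\subseteq\mathbf M)\le(2m/n)^{|L|}\,m^{f_0}\,(2e/m)^{|L|}\le\big((4e)^dn^{1-d}\big)^{|F|}.$$
Apply the spread theorem. ∎

**Proposition 9.** *For $c>c_d$, we have $n^{-1}\log N_n(c,0)\to S(c)$ in probability.*

*Proof.* The upper bound is in Proposition 7. For the lower bound, fix $c'\in(c_d,c)$ and $0<\eta<S(c')$. By Proposition 7 and continuity of $S$, there is a sequence $\rho_n\to0$ such that whp
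$$N_n(c',\rho_n)\ge e^{n(S(c')-\eta)}.$$

Colour each edge blue with probability $\gamma$, and red otherwise. Put $m_0=\lfloor\lambda n\rfloor$ and $n'=n-m_0$, where $\gamma,\lambda>0$ are small. For any fixed $m_0$-set $I_0$, the red edges avoiding $I_0$ form a rescaled copy of the model of size $n'$. So whp they contain at least $e^{n'(S(c')-\eta)}$ matchings that miss only $o(n)$ further vertices and have cost at most
$$c'n(1-\lambda)^{2-d}/(1-\gamma).\tag{17}$$
By Markov's inequality, whp this holds for at least half of all $I_0$.

For each such $I_0$, there are $e^{o(n)}$ possible uncovered sets. So one of them, $I\supseteq I_0$, is the exact uncovered set of at least $e^{n'(S(c')-\eta)-o(n)}$ of these matchings. Each $I$ arises from at most $e^{o(n)}$ sets $I_0$. Restricting to the most common size $m=m_0+o(n)$ gives a family $\mathcal F$ as in Lemma 8.

The family $\mathcal F$ is independent of the blue edges. So whp some member has a blue perfect matching of cost $O_d(\lambda/\gamma)n$. This completes all the corresponding red matchings. Choose $\gamma$ small, and then $\lambda$ small, so that this cost plus (17) is at most $cn$. Finally let $\lambda,\eta\to0$ and $c'\to c$. ∎

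### Proof of Theorem 1

Section 2 proved the assertions about (1), $\beta_d$ and the expansion of $c_d$. Proposition 9 is part (b). It also shows that $C_n\le c$ whp for every $c>c_d$.

Now let $0<c_0<c_d$. Since $S(c_d)=0$, we can choose $c>c_d$ and $\eta>0$ with $S(c)+\eta<\log(c/c_0)$. Keep each edge with probability $c_0/c$. By scaling, the probability that some perfect matching of cost at most $cn$ survives equals $\mathbb P(C_n\le c_0)$. Therefore
$$\mathbb P(C_n\le c_0)\le\mathbb P\big(N_n(c,0)>e^{n(S(c)+\eta)}\big)+e^{n(S(c)+\eta)}(c_0/c)^n\longrightarrow0.$$
So $C_n\to c_d$ in probability.

Splitting the edges into $r$ independent colour classes gives $\mathbb P(C_n>rx)\le\mathbb P(C_n>x)^r$. With $x=c_d+1$, this proves uniform integrability, and (a) follows.

For (c), assignments of cost above $Ln$ contribute at most $e^{-\beta Ln/2}(2/\beta)^n$ in expectation, which is negligible for large $L$. Divide the remaining costs into short intervals, and apply (a) and Proposition 9. This gives, in probability,
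$$\frac1n\log\sum_Me^{-\beta w(M)}\to\sup_{c>c_d}\big(S(c)-\beta c\big).$$
On this range $S'(c)=\beta(c)$ decreases from $\beta_d$ to $0$. The supremum is therefore $s(\beta)-\beta c(\beta)$ for $\beta\le\beta_d$, and $-\beta c_d$ for $\beta\ge\beta_d$. ∎
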